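# Sharp lifespan and shock formation for the three-dimensional nonlinear thermoelastic system of type II and for nonlinear elastic waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we determine how long small solutions to the nonlinear Green–Naghdi system of type II in $\mathbb R^3$ stay smooth, and how they break down. The material is any isotropic one with three distinct wave speeds, and the data are arbitrary smooth compactly supported functions of size $\varepsilon$. We prove that the lifespan satisfies $\varepsilon\ln T_\varepsilon\to\tau_*$, where $\tau_*$ is given explicitly by the radiation fields of the linear double waves. Whenever $\tau_*<\infty$, the first singularity is a shock: strain and temperature remain of size $\varepsilon/t$, while their gradients grow like $(T_\varepsilon-t)^{-1}$. No symmetry or non-degeneracy of the data is required, and the shock need not occur in the fastest wave. The same results hold for three-dimensional nonlinear elasticity, where they give the exact form of John's almost global existence theorem.

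**AMS Classification (2020)** 74F05, 74B20, 35L67, 35B44, 35B40, 35Q74

## 1. Introduction

### 1.1. Background for the thermoelastic system of type II

In the type II theory of Green and Naghdi [9], heat travels as an undamped wave. The unknowns are the displacement $u$, the temperature difference $\theta$ and the thermal displacement $\alpha$. For a free energy $\mathcal W=\mathcal W(F,\theta,g)$, the balances of momentum and entropy in $\mathbb R^3$ read
$$
\begin{cases}
u_{tt}=\operatorname{div}\mathcal W_F(\nabla u,\theta,\nabla\alpha),\\
-\partial_t\mathcal W_\theta(\nabla u,\theta,\nabla\alpha)=\operatorname{div}\mathcal W_g(\nabla u,\theta,\nabla\alpha),\qquad \alpha_t=\theta,\\
(u,u_t,\alpha,\theta)(0,x)=\varepsilon(u_0,u_1,\alpha_0,\theta_0)(x).
\end{cases}\tag{1.1}
$$
We consider
$$
\mathcal W=\frac{a^2}{2}|F|^2+\frac{b^2-a^2}{2}(\operatorname{tr}F)^2-\gamma\theta\operatorname{tr}F-\frac{\theta^2}{2}+\frac\kappa2|g|^2+\mathcal N(F,\theta,g),\tag{1.2}
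$$
with $b>a>0$, $\kappa>0$ and $\gamma\neq0$. The function $\mathcal N$ is smooth near the origin, has vanishing derivatives of order at most two there, and satisfies
$$\mathcal N(QFQ^{\mathrm T},\theta,Qg)=\mathcal N(F,\theta,g)\quad\text{for }Q\in SO(3).$$
This covers the frame-indifferent isotropic materials, after normalizing units and discarding terms which do not affect (1.1).

The linearization of (1.1) has shear waves with speed $a$ and two longitudinal waves. Their speeds $\nu_1>b>\nu_2$ are the positive roots of
$$(\nu^2-b^2)(\nu^2-\kappa)=\gamma^2\nu^2.\tag{1.3}$$
Chen and Ikehata [7] showed that a combination of these two waves, which they called double waves, governs the large time $L^2$ growth of linear solutions in low dimensions. Their work follows the decay theory for the dissipative type III model, see [24]. For global solutions in nonlinear thermoelasticity under restrictions on the quadratic terms, we refer to [17, 23].

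Deleting $\theta$ and $\alpha$ from (1.1) gives nonlinear elasticity. For this system John proved blow-up of small radial solutions [12]. For general data he proved almost global existence, with a lower bound for $\liminf\varepsilon\ln T_\varepsilon$ [13]; see also [14]. Agemi [1] and Sideris [19] obtained global solutions under a null condition on the pressure waves.

Without symmetry, shock formation from small data is known for scalar quasilinear wave equations and for fluids. Alinhac [3, 4] proved it for non-degenerate data, and Christodoulou [8] and Speck [21] developed a geometric theory which does not need that condition; see the survey [10]. Shock formation for the Euler equations with vorticity is treated in [6, 15, 18].

### 1.2. Motivations and difficulties

The linear theory leaves the following question.

> **Question I.** *For how long do the double waves describe the nonlinear system, and what is its exact lifespan?*

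Formal geometric optics assigns a Burgers equation to each longitudinal wave. It thus predicts a breakdown time, but says nothing once the gradients are large. This leads to the harder question.

> **Question II.** *Do general small solutions of a fully coupled system with several speeds really form a shock?*

As far as we know, this is open already for elasticity. The shocks in [5] are obtained from plane waves. Speck [22] treats nearly plane waves for a class of two-speed systems, in which the fastest wave solves a scalar wave equation and forms the shock.

There are two obstacles. First, in characteristic coordinates the energy degenerates with the Jacobian $\mu$. One must show that it grows like a power of $1/\mu$ which is independent of the number of derivatives. The geometric proofs achieve this through the wave operator of one Lorentzian metric, which (1.1) does not have. Second, the wave with speed $\nu_2$ may break first. Faster waves cross its characteristic surfaces, so the energy flux through these surfaces has no sign.

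### 1.3. Main purposes of this manuscript

We answer both questions, for (1.1) and for elasticity.

- In Section 3 we justify the nonlinear double waves profile until $\min\mu=\varepsilon^{20}$. We use the weighted estimates of [14, 20] and the asymptotic equation of John and Hörmander [11, 13].
- In Section 4 we continue the solution until $\min\mu=0$. This is the main new step. It works directly with a first order symmetric system and any simple characteristic speed.

Several tools in Section 4 have known origins. The unfolding of the singularity, the good unknown and the ghost weight are due to Alinhac [2, 3, 4]. Degenerate energies and the descent to bounded lower norms are due to Christodoulou [8]. Damping of high derivatives by scaling weights is familiar from self-similar variables [6].

The new device is a single anisotropic energy. At its top order, scaling weights take the place of the missing flux. Below the top order, a matrix ghost weight restores a positive flux at the price of one angular derivative, which the same weights can pay for.

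**Notation.** We write $x=r\omega$ with $|\omega|=1$, $\nabla=\omega\partial_r+r^{-1}\nabla_\omega$ and $\langle q\rangle=(1+q^2)^{1/2}$. The data are smooth and supported in $|x|\le r_0$. Constants in $\lesssim$ and $\approx$ are independent of $\varepsilon$ and of time, and $o(1)$ tends to zero uniformly as $\varepsilon\downarrow0$. The cut-off $\chi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. We put $t_0=\ln(1/\varepsilon)$.

## 2. Main results

### 2.1. Results for the thermoelastic system of type II

For $j=1,2$ set $m_j=(b^2-\nu_j^2)/\gamma$, so that $m_1m_2=-b^2$, and
$$
\Gamma_j=\frac{\nu_j}{2(b^2+m_j^2)}\,\frac{d^3}{dz^3}\mathcal N\Big(z\,\omega\otimes\omega,\ zm_j,\ -\frac{zm_j}{\nu_j}\omega\Big)\Big|_{z=0}.
$$
These material constants do not depend on $\omega$. With $\theta_1=\kappa\Delta\alpha_0-\gamma\operatorname{div}u_1$ and the Radon transform $\mathcal Rf(q,\omega)=\int_{x\cdot\omega=q}f\,dS$, define
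$$
f_{j,l}=\frac{b^2\operatorname{div}u_l+m_j\theta_l}{b^2+m_j^2}\quad(l=0,1),\qquad
\mathcal F_j=\frac1{4\pi\nu_j}\Big(\frac1{\nu_j}\mathcal Rf_{j,1}-\partial_q\mathcal Rf_{j,0}\Big).
$$
Finally, define $\tau_*\in(0,\infty]$ by
$$\frac1{\tau_*}=\max_{j,q,\omega}\big(-\Gamma_j\,\partial_q\mathcal F_j(q,\omega)\big).\tag{2.1}$$
Let $T_\varepsilon$ be the lifespan of the smooth solution to (1.1).

**Theorem 2.1.** *Let $a\ne\nu_2$ and $u_0,u_1,\alpha_0,\theta_0\in C_c^\infty(\mathbb R^3)$. Then*
$$\lim_{\varepsilon\downarrow0}\varepsilon\ln T_\varepsilon=\tau_*.$$
*If $\Gamma_1=\Gamma_2=0$, then $T_\varepsilon=\infty$ for small $\varepsilon$.*

**Remark 2.1.** Since $\mathcal F_j$ vanishes for $|q|\ge r_0$, we have $\tau_*<\infty$ exactly when some $\Gamma_j\mathcal F_j\not\equiv0$. The two terms of $\mathcal F_j$ have opposite parity under $(q,\omega)\mapsto(-q,-\omega)$, so $\mathcal F_j\equiv0$ only if $f_{j,0}=f_{j,1}=0$. Hence $\Gamma_1=\Gamma_2=0$ is necessary and sufficient for small data global existence. If $\Gamma_1\Gamma_2\ne0$, blow-up occurs for small $\varepsilon$ as soon as one of $\operatorname{div}u_0,\operatorname{div}u_1,\alpha_0,\theta_0$ is non-trivial.

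**Theorem 2.2.** *Assume in addition that $\tau_*<\infty$, and fix $l\in\mathbb N$. The following statements hold for small $\varepsilon$.*

(a) *On $[0,T_\varepsilon)\times\mathbb R^3$ one has $|u_t|+|\nabla u|+|\theta|+|\nabla\alpha|\lesssim\varepsilon(1+t)^{-1}$.*

(b) *For $t$ close to $T_\varepsilon$,*
$$\|\nabla\theta(t)\|_{L^\infty}\approx\|\nabla\operatorname{div}u(t)\|_{L^\infty}\approx\|\nabla(u_t,\nabla u,\theta,\nabla\alpha)(t)\|_{L^\infty}\approx\frac1{T_\varepsilon-t}.$$

(c) *There are $\delta>0$ and functions $\psi_j(t,y,\omega)$, defined for $t_0\le t<T_\varepsilon$ and $|y|\le\delta t/4$, such that at $x=(\nu_jt+y+\psi_j)\omega$,*
$$\frac t\varepsilon(\operatorname{div}u,\theta)=(1,m_j)\mathcal F_j(y,\omega)+o(1),\qquad \psi_j=(\varepsilon\ln t)\Gamma_j\mathcal F_j(y,\omega)+o(1).$$
*The errors are $o(1)$ in $C^l_{y,\omega}$, uniformly up to $T_\varepsilon$. The Jacobians $1+\partial_y\psi_j$ are positive, and their minimum over $j,y,\omega$ tends to zero as $t\uparrow T_\varepsilon$.*

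**Remark 2.2.** Either wave can break first. For example, let $u_1=0$, $\alpha_0=0$ and $\theta_0=m_2\operatorname{div}u_0\not\equiv0$. Then $\mathcal F_1\equiv0$, and for $\Gamma_2\ne0$ the shock forms in the slower longitudinal wave.

### 2.2. Results for nonlinear elastic waves

Consider $u_{tt}=\operatorname{div}\mathcal W_F(\nabla u)$ with data $\varepsilon(u_0,u_1)$, where $\mathcal W(F)$ is given by (1.2) with $\theta=0$, $g=0$. There is one longitudinal wave. We set $\nu_1=b$ and $m_1=0$, so that
$$
\Gamma_1=\frac1{2b}\frac{d^3}{dz^3}\mathcal W(z\,\omega\otimes\omega)\Big|_{z=0},\qquad
\mathcal F_1=\frac{\mathcal R\operatorname{div}u_1-b\,\partial_q\mathcal R\operatorname{div}u_0}{4\pi b^2}.
$$

**Theorem 2.3.** *For all $u_0,u_1\in C_c^\infty(\mathbb R^3)$, Theorems 2.1 and 2.2 hold for nonlinear elasticity, with $j=1$ and the statements on $\theta,\alpha$ omitted. In particular, if $\Gamma_1\neq0$ and $(\operatorname{div}u_0,\operatorname{div}u_1)\not\equiv0$, then for small $\varepsilon$ a shock forms at the time $T_\varepsilon=\exp\big((\tau_*+o(1))/\varepsilon\big)$.*

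**Remark 2.3.** For elasticity, the lower bound goes back to [13], and global existence for $\Gamma_1=0$ is due to [1, 19]. The new assertions are the upper bound and the description of the singularity for general data. A Saint Venant–Kirchhoff material, for instance, has $\Gamma_1=3b/2$.

## 3. Large time behavior before the shock

### 3.1. Pretreatment by reductions

Introduce the entropy $\eta=-\mathcal W_\theta$, the state $U=(v,\eta,F,g)=(u_t,\eta,\nabla u,\nabla\alpha)\in\mathbb R^{16}$, and the energy $\mathcal H(U)=\frac12|v|^2+\mathcal W+\theta\eta$. Then $\mathcal H'=(v,\theta,\mathcal W_F,\mathcal W_g)$. The quadratic part of $2\mathcal H$ is
$$|v|^2+a^2|F|^2+(b^2-a^2)(\operatorname{tr}F)^2+(\eta-\gamma\operatorname{tr}F)^2+\kappa|g|^2.$$
It defines a scalar product $\langle\cdot,\cdot\rangle$ on $\mathbb R^{16}$, to which norms and symmetry will refer. With
$$J(\xi)(z_1,z_2,z_3,z_4)=-(z_3\xi,\ z_4\cdot\xi,\ z_1\otimes\xi,\ z_2\xi),\qquad A(U,\xi)=J(\xi)\mathcal H''(U),$$
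the system (1.1) is equivalent to
$$\partial_tU+A(U,\nabla)U=0,\qquad \mathcal C(\nabla)U:=(\operatorname{curl}F,\operatorname{curl}g)=0.\tag{3.1}$$
Writing $A(\xi)=A(0,\xi)$, we also have the conservation form
$$(\partial_t+A(\nabla))U=\sum_i\partial_if^i(U),\qquad f^i(U)=O(|U|^2).\tag{3.2}$$
Orthogonal matrices act on states by $\varrho(Q)U=(Qv,\eta,QFQ^{\mathrm T},Qg)$. The next lemma is proved in the appendix.

**Lemma 3.1.** *For $U$ near zero the following properties hold.*

(i) *There is a smooth positive symmetric matrix $\Sigma(U)$ with $\Sigma(0)=\mathrm{Id}$ such that $\Sigma(U)A(U,\xi)$ is symmetric. Moreover, $A(\varrho(Q)U,Q\xi)=\varrho(Q)A(U,\xi)\varrho(Q)^{-1}$ for $Q\in SO(3)$.*

(ii) *The range of $A(\omega)$ is $\ker\mathcal C(\omega)$. Its non-zero eigenvalues are $\pm a$ (double) and $\pm\nu_j$ (simple). An eigenvector for $\nu_j$ is*
$$\mathbf e_j(\omega)=(-\nu_j\omega,\ m_j+\gamma,\ \omega\otimes\omega,\ -m_j\omega/\nu_j).$$

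(iii) *Let $\Pi(\omega)$ be the eigenprojection for $c\in\{a,\nu_1,\nu_2\}$. Then $\Pi A(\nabla_\omega)(\Pi Y)=c\,\Pi Y$ for every smooth $Y(\omega)$.*

(iv) *Let $A'(z,\omega)=\partial_UA(0,\omega)[z]$. If $c=\nu_j$, then $\Pi A'(\mathbf e_j,\omega)\mathbf e_j=\Gamma_j\mathbf e_j$. If $c=a$, then $\Pi A'(\Pi z,\omega)\Pi=0$ for all $z$.*

We use the standard local theory for symmetric hyperbolic systems [16, Chapter 2]. A unique smooth solution exists with values in a fixed small ball, and it has finite propagation speed. It continues as long as $U$ stays in a compact part of that ball and $\nabla U$ stays bounded.

Let $U^{\rm lin}$ solve the linearized problem with $\varepsilon=1$. By (1.3), its combinations $\phi_j=(b^2\operatorname{div}u+m_j\theta)/(b^2+m_j^2)$ solve $\partial_t^2\phi_j=\nu_j^2\Delta\phi_j$ with data $(f_{j,0},f_{j,1})$, and $\operatorname{div}u=\phi_1+\phi_2$. By Huygens' principle and the radiation field expansion [11, Section 6.2], $\phi_j$ is supported in $|r-\nu_jt|\le r_0$, and
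$$t\phi_j\big(t,(\nu_jt+q)\omega\big)=\mathcal F_j(q,\omega)+O(t^{-1})\tag{3.3}$$
for large $t$. The same holds after any number of derivatives $t\partial_t,\partial_q,\nabla_\omega$.

Let $X$ denote any of $\partial_1,\partial_2,\partial_3$, the scaling field $S=t\partial_t+r\partial_r$, and the three generators $\Omega_i$ of the action $Y\mapsto\varrho(Q)^{-1}Y(Q\,\cdot)$. On scalars, $\Omega_i$ is the usual rotation field. These fields preserve the constraint in (3.1), and commute with $\partial_t+A(\nabla)$ up to a multiple of this operator.

The usual Sobolev energy estimates give $\|U-\varepsilon U^{\rm lin}\|_{H^l}\lesssim\varepsilon^2(1+t)$ on $[0,t_0]$ for every $l$. By the equation and the support property, each fixed word $X^I$ therefore satisfies
$$\|X^I(U-\varepsilon U^{\rm lin})(t)\|_{L^2\cap L^\infty}\lesssim\varepsilon^{3/2}\qquad(0\le t\le t_0).\tag{3.4}$$

### 3.2. Weighted decay estimates

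Let $d=\min|r-ct|$, the minimum being over $c\in\{a,\nu_1,\nu_2\}$. Fix a small $\delta>0$ such that $0,a,\nu_1,\nu_2$ are at least $8\delta$ apart. The following lemma is a form of the estimates in [14, 20].

**Lemma 3.2.** *Let $t\ge1$ and $\mathcal C(\nabla)Y=0$, and put $\mathcal K[Y]=|Y|+|SY|+|\Omega Y|+t|(\partial_t+A(\nabla))Y|$. Then*
$$d\,|\nabla Y|\lesssim\mathcal K[Y]\quad\text{for }r\ge\delta t,\qquad t\big\|\nabla\big(\chi(\tfrac r{\delta t})Y\big)\big\|_{L^2}\lesssim\|\mathcal K[Y]\|_{L^2(r\le2\delta t)}.$$

*Proof.* We start from
$$tA(\nabla)Y-r\partial_rY=t(\partial_t+A(\nabla))Y-SY.\tag{3.5}$$
The left side equals $(tA(\omega)-r)\partial_rY+\frac trA(\nabla_\omega)Y$. For $r\ge\delta t$, all eigenvalues of $tA(\omega)-r$ have modulus $\gtrsim d$, and $d\lesssim r$. This gives the first estimate.

By Lemma 3.1(ii) and Plancherel's theorem, $\|\nabla Y'\|_{L^2}\lesssim\|A(\nabla)Y'\|_{L^2}+\|\mathcal C(\nabla)Y'\|_{L^2}$. Apply this to $Y'=\chi(r/\delta t)Y$ and use (3.5). The term $r\partial_rY'$ is absorbed when $\delta$ is small. ∎

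Fix a large even integer $K$, and then a small $\sigma>0$. Exponents $C\sigma$ will occur finitely many times, with $C$ depending only on $K$, and we take $\sigma$ so small that $C\sigma\le1/10$ each time. Put $E_l=\big(\sum_{|I|\le l}\|X^IU\|_{L^2}^2\big)^{1/2}$. On an interval $[t_0,T]$ we assume
$$E_K\le\varepsilon t^\sigma,\qquad |X^IU|\le\varepsilon t^{-1+\sigma}\quad\text{for }|I|\le K/2+1.\tag{3.6}$$

**Lemma 3.3.** *Under (3.6), for $|I|\le K-4$,*
$$|X^IU|\lesssim\varepsilon t^{-1+3\sigma}\langle d\rangle^{-1},\qquad\|\nabla X^IU\|_{L^2(r\le\delta t)}\lesssim\varepsilon t^{-2+3\sigma}.\tag{3.7}$$

*Proof.* Let $Y=A(\nabla)^{-1}U$, where the symbol is inverted on its range and set to zero on its kernel. Then $U=A(\nabla)Y$ and $\mathcal C(\nabla)Y=0$. By (3.2), $(\partial_t+A(\nabla))Y$ is obtained from the $f^i(U)$ by homogeneous multipliers of order zero, smooth away from the origin. This class of multipliers is stable under commutation with $X$.

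By (3.6), $\|X^If^i(U)\|_{L^2}\lesssim\varepsilon^2t^{-1+2\sigma}$ for $|I|\le K$. Since $C_c^\infty(\mathbb R^3)\subset\dot H^{-1}$, the linear energy inequality and (3.4) give $\|X^IY\|_{L^2}\lesssim\varepsilon t^{2\sigma}$. Lemma 3.2 now yields
$$\|\langle d\rangle X^IU\|_{L^2}\lesssim\varepsilon t^{2\sigma}\qquad(|I|\le K-1).$$
For $r\ge\delta t$, the pointwise bound follows from the Sobolev inequality on an annulus of unit width containing $x$:
$$r|f(x)|\lesssim\sum_{|I|\le3}\|(\nabla,\Omega)^If\|_{L^2(\text{annulus})}.\tag{3.8}$$

On $r\le2\delta t$ we have $d\approx t$. The weighted bound and (3.6) then give $\|\mathcal K[X^IU]\|_{L^2(r\le2\delta t)}\lesssim\varepsilon t^{-1+3\sigma}$ for $|I|\le K-2$. A second application of Lemma 3.2, together with $\|f\|_{L^\infty}\lesssim\|\nabla f\|_{H^1}$, completes the proof. ∎

The same argument shows that $|X^IU^{\rm lin}|\lesssim(1+t)^{-1}\langle d\rangle^{-1}$. By (3.4), the inequalities (3.6) thus hold strictly at $t_0$.

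### 3.3. The nonlinear double waves profile

For $c\in\{a,\nu_1,\nu_2\}$, we use in the zone $|r-ct|\le2\delta t$ the variables
$$s=\ln t,\qquad q=r-ct,\qquad U=\varepsilon t^{-1}\overline W(s,q,\omega).$$
We write $D=\partial_s=S-q\partial_q$ and $s_0=\ln t_0$. The notation $f=\mathcal O(M)$ means that $f$ and its derivatives of order at most $K-8$ with respect to $D,\partial_q,q\partial_q,\Omega$ are $\lesssim M$. It is used in the same way for functions of $(s,y,\omega)$, where $D$ is taken at fixed $y$.

**Proposition 3.1.** *Assume (3.6), and let $\varepsilon\ln T\le\bar\tau$ for a fixed $\bar\tau$. In the zone $c=a$ one has $\overline W=\mathcal O(\langle q\rangle^{-3/4})$. In the zone $c=\nu_j$ there are scalar functions $\overline w(s,q,\omega)=\mathcal O(t^{C\sigma})$ and $\psi^0(s,y,\omega)$ such that*
$$\overline W=\overline w\,\mathbf e_j+\mathcal O(t^{-1+C\sigma}),\qquad D\psi^0=\varepsilon\Gamma_jw,\qquad w:=\overline w(s,y+\psi^0,\omega),\tag{3.9}$$
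$$w=\mathcal F_j+o(1)\mathcal O(\langle y\rangle^{-3/4}),\qquad\psi^0=\varepsilon s\Gamma_j\mathcal F_j+o(1)\mathcal O(\langle y\rangle^{-3/4}).\tag{3.10}$$
*If $\Gamma_1=\Gamma_2=0$, the restriction on $T$ is not needed.*

*Proof.* In the zone, $q(tA(\omega)-r)^{-1}$ is a smooth function of $(r/t,\omega)$. Hence (3.5) expresses $q\partial_qU$ through $U$, $SU$, $\Omega U$ and $t\,\partial_if^i(U)$. Induction on the number of fields $q\partial_q$, starting from (3.7), gives
$$\overline W=\mathcal O(t^{C\sigma}\langle q\rangle^{-1}).\tag{3.11}$$
This holds with $K-4$ derivatives, which covers the losses in the next two steps.

The equation for $\overline W$ is
$$(D-1)\overline W+t\big(A(U,\omega)-c\big)\partial_q\overline W+\frac trA(U,\nabla_\omega)\overline W=0.\tag{3.12}$$
It shows that $\partial_q(1-\Pi)\overline W=\mathcal O(t^{-1+C\sigma}\langle q\rangle^{-1})$. We integrate from $q=2\delta t$, use (3.11) there, and absorb a logarithm, to obtain
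$$(1-\Pi)\overline W=\mathcal O(t^{-1+C\sigma}).$$

Next apply $\Pi$ to (3.12). By (3.11), replacing $t/r$ with $1/c$ produces an error $\mathcal O(t^{-1+C\sigma})$. So does inserting the cut-off in $Y=\chi(q/\delta t)\Pi\overline W$. Lemma 3.1(iii) then gives
$$DY+\varepsilon\Pi A'(Y,\omega)\partial_qY=\mathcal O(t^{-1+C\sigma}),\qquad \overline W-Y=\mathcal O(t^{-1+C\sigma}).$$
The errors live where $\langle q\rangle\lesssim t$, and there
$$t^{-1+C\sigma}\le t^{-9/10}\lesssim t^{-3/20}\langle q\rangle^{-3/4}.\tag{3.13}$$

For $c=a$ the quadratic term vanishes. Also $Y(s_0)=\mathcal O(\langle q\rangle^{-1})$, by (3.4) and the linear version of (3.11). Integration in $s$ proves the first claim.

For $c=\nu_j$ write $Y=\overline w\,\mathbf e_j$. Then
$$D\overline w+\varepsilon\Gamma_j\overline w\,\partial_q\overline w=\rho,\qquad\rho=\mathcal O(t^{-1+C\sigma}).$$
The $F$-component of $\mathbf e_j$ has trace one. Therefore (3.3) and (3.4) give $\overline w(s_0)=\mathcal F_j+\mathcal O(t_0^{-9/10})$.

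Define $\psi^0$ by the differential equation in (3.9), with $\psi^0(s_0)=0$. Then $Dw=\rho(s,y+\psi^0,\omega)$. Thus $w$ and $\psi^0$ are bounded, and $\langle y+\psi^0\rangle\approx\langle y\rangle$. Let $w_l,\psi_l^0$ be the collections of derivatives of order $l$ in $\partial_y,y\partial_y,\Omega$. If the lower orders are bounded, (3.13) gives
$$|D\psi^0_l|\lesssim\varepsilon|\Gamma_j||w_l|,\qquad|Dw_l|\lesssim t^{-3/20}\langle y\rangle^{-3/4}(1+|\psi^0_l|).$$
We have $\int\varepsilon|\Gamma_j|\,ds\lesssim1$ and $\int t^{-3/20}ds=o(1)$. Gronwall's inequality bounds $w_l$ and $\psi^0_l$, and one more integration gives (3.10) for these derivatives. Derivatives containing $D$ are read off from the two differential equations. ∎

Together with (3.7), the proposition shows that $|U|\lesssim\varepsilon/t$ everywhere. It also gives, for $|I|\le K-8$,
$$|X^IU|\lesssim\varepsilon t^{-1}\langle d\rangle^{-3/4}\qquad\text{if }|r-\nu_jt|\ge\delta t/4\text{ for }j=1,2.\tag{3.14}$$

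### 3.4. Sharp lower bound for the lifespan

Let $\mu=1+\partial_y\psi^0$. It is positive, being the Jacobian of the flow of a smooth vector field. Let $\lambda(s)\in(0,1]$ be its minimum over $j,y,\omega$. By (3.9) and (3.10),
$$\mu=1+\varepsilon s\Gamma_j\partial_y\mathcal F_j+o(1),\quad D\mu=\varepsilon\big(\Gamma_j\partial_y\mathcal F_j+o(1)\big),\quad\lambda=1-\frac{\varepsilon s}{\tau_*}+o(1).\tag{3.15}$$

**Proposition 3.2.** *If $\tau_*<\infty$, there is $t_1=e^{s_1}<T_\varepsilon$ such that (3.6) holds on $[t_0,t_1]$ and*
$$\lambda(s_1)=\varepsilon^{20},\qquad\varepsilon s_1=\tau_*+o(1).$$
*If $\tau_*=\infty$, then $\varepsilon\ln T_\varepsilon\to\infty$. If $\Gamma_1=\Gamma_2=0$, then $T_\varepsilon=\infty$ for small $\varepsilon$.*

*Proof.* Let $\tau_*<\infty$ and $\bar\tau=2\tau_*$. Changing back from $y$ to $q$ in Proposition 3.1, and using (3.14), we find
$$|U|+|XU|\lesssim\frac\varepsilon{t\lambda},\qquad|X^IU|\lesssim\frac{\varepsilon}{t\lambda^{C}}\quad(|I|\le K/2+1).\tag{3.16}$$

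The expression $(\partial_t+A(U,\nabla))X^IU$ is a sum of products $X^{I_1}U\cdots X^{I_N}U\,\nabla X^{I_0}U$ with bounded coefficients. Here $N\ge1$, $|I_0|<|I|$ and $\sum|I_i|\le|I|$. If one factor has order $|I|$, the others have order at most one. The energy inequality with the symmetrizer $\Sigma$ therefore gives, for $l\le K$ and $E_{-1}=0$,
$$E_l(s)\lesssim\varepsilon+\int_{s_0}^s\varepsilon\big(\lambda^{-1}E_l+\lambda^{-C}E_{l-1}\big)\,ds'.$$

By (3.15), $D\mu\le-\varepsilon/(5\tau_*)$ wherever $\mu\le1/2$. So $\lambda$ decreases at least at this rate once it is below $1/2$, and $\int\varepsilon\lambda^{-1}ds'\lesssim1+\ln(1/\lambda(s))$. Induction on $l$ gives $E_K\lesssim\varepsilon\lambda^{-C}$.

As long as $\lambda\ge\varepsilon^{20}$, we have $\lambda^{-C}=o(1)t^\sigma$. Indeed, either $\lambda\ge1/2$ and $t\ge t_0$, or $t\ge e^{\tau_*/(3\varepsilon)}$. Hence the last bound and (3.16) strictly improve (3.6), and the solution continues. By (3.15), $\lambda$ reaches $\varepsilon^{20}$ when $\varepsilon s=\tau_*+o(1)$.

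If $\tau_*=\infty$, then $\lambda=1+o(1)$, and the argument applies with any $\bar\tau$. If $\Gamma_1=\Gamma_2=0$, then $\lambda\equiv1$ and $E_K\lesssim\varepsilon t^{C\varepsilon}$, so (3.6) holds for all time. ∎

## 4. Shock formation

In this section $\tau_*<\infty$. Note that $t_1^{-1}$ is smaller than every power of $\varepsilon$. We fix
$$k=420n,\qquad K=2k,$$
where the integer $n\ge3$ will be chosen later. **The symbol $C_0$ denotes constants which depend only on the material and the data, and not on $n$.** All other constants, and the smallness of $\varepsilon$, may depend on $n$.

### 4.1. Pretreatment by characteristic coordinates

We treat both longitudinal zones at once, and mostly suppress the index in $c=\nu_j$. For small $U$ and $\xi$ near the unit sphere, let $\Lambda(U,\xi)$ be the simple eigenvalue of $A(U,\xi)$ near $c|\xi|$. Let $\mathbf e(U,\xi)$ be a smooth eigenvector extending $\mathbf e_j$, and put
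$$B(U,\xi)=\Sigma(U)\big(\Lambda(U,\xi)-A(U,\xi)\big).$$
This matrix is symmetric, with kernel $\mathbb R\mathbf e$. Thus $|Bz|$ controls the component of $z$ orthogonal to $\mathbf e$. We make no assumption on the sign of $B$.

For $s\ge s_1$ we introduce coordinates $(s,y,\omega)$ by $r=ct+y+\psi(s,y,\omega)$, where
$$D\psi=t\big(\Lambda(U,\zeta)-c\big),\qquad\zeta=\omega-r^{-1}\nabla_\omega\psi,\qquad\psi(s_1)=\psi^0(s_1).\tag{4.1}$$
For each $y$ this is a Hamilton–Jacobi equation on the sphere. By the method of characteristics, it has a smooth solution as long as $t<T_\varepsilon$ and $\psi$ stays bounded in $C^2$. We work on the shrinking domain
$$\mathcal D(s)=\{|y|\le\delta t_1/2-\bar c(t-t_1)\}\times\mathbb S^2,$$
where the constant $\bar c$ exceeds $8|B|$ and all characteristic speeds. Unmarked integrals are over $\mathcal D(s)$, with measure $dy\,d\omega$.

Write $\mu=1+\psi_y$ and $U=\varepsilon t^{-1}W(s,y,\omega)$, and again let $\lambda(s)=\min_{j,y,\omega}\mu$. The Cartesian derivatives are
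$$\partial_t|_x=t^{-1}D-\Lambda\mu^{-1}\partial_y,\qquad\nabla=\zeta\mu^{-1}\partial_y+r^{-1}\nabla_\omega.\tag{4.2}$$
With $B,\Lambda,\mathbf e$ evaluated at $(U,\zeta)$, the system becomes
$$PW:=\mu\,\mathcal TW-tBW_y=0,\qquad\mathcal T=\Sigma\Big(D-1+\frac trA(U,\nabla_\omega)\Big).\tag{4.3}$$
In particular,
$$\langle\mathbf e,\mathcal TW\rangle=0.\tag{4.4}$$

Let $h$ denote any smooth function of $\varepsilon,t^{-1},y/t,\omega,W,\psi,\nabla_\omega\psi$ which vanishes when $W=0$ and $\nabla_\omega\psi=0$. Taylor's formula and $\omega\cdot\nabla_\omega=0$ give
$$B=B(0,\omega)+t^{-1}h,\qquad D\psi=\varepsilon\,\ell W+t^{-1}h,\tag{4.5}$$
where the linear form $\ell=\partial_U\Lambda(0,\omega)$ satisfies $\ell\mathbf e_j=\Gamma_j$. Likewise,
$$L:=D+\frac tr\Lambda_\xi\cdot\nabla_\omega=D+t^{-1}h\cdot\nabla_\omega.$$

Let $Z$ denote any of $D,\Omega_1,\Omega_2,\Omega_3,\partial_y$. By covariance, all these fields commute with $B(0,\omega)$ and with $\ell$.

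**Lemma 4.1.** *At $s=s_1$, for $|I|\le k$,*
$$|Z^I(W-\mathcal F_j\mathbf e_j)|+|Z^I(\psi-\tau_*\Gamma_j\mathcal F_j)|=o(1)\langle y\rangle^{-3/4}.$$

*Proof.* By (3.9) and (4.5), $\psi$ solves $D\psi=\varepsilon\Gamma_j\overline w(s,y+\psi,\omega)$ up to an error. As a function of $(s,y,\omega,\psi,\nabla_\omega\psi)$, this error is $O(t^{-1+C\sigma})$ at $s_1$, with its derivatives. The function $\psi^0$ solves the equation without error and agrees with $\psi$ at $s_1$. The derivatives of $\overline w$ are $O(t^{C\sigma})$.

Differentiate both equations and use induction on the number of $D$'s. This gives $Z^I(\psi-\psi^0)=O(t^{-1+C\sigma})$ at $s_1$, and hence $Z^I(W-w\mathbf e_j)=O(t^{-1+C\sigma})$. Now apply (3.10) and (3.13). ∎

### 4.2. The weighted energy

Suppose that the word $Z^I$ contains $i_D$ fields $D$, $i_\Omega$ rotations and $i_y$ fields $\partial_y$. Define
$$[I]=\tfrac65i_D+i_\Omega+\tfrac45i_y,\qquad p(I)=\max\{[I]-42n,\,0\}.$$
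These weights have the two properties
$$p(I)=0\ \text{ if }|I|\le35n,\qquad p(I)\ge\tfrac7{10}k+\tfrac25i_D\ge\tfrac{11}{10}i_D\ \text{ if }|I|=k.\tag{4.6}$$
Set
$$W_I=Z^IW,\qquad\psi_I=Z^I\psi,\qquad H_I=\psi_I/\mu,\qquad V_I=W_I-H_IW_y.$$
Let $\beta_I(y)=t_1^{-1/2}\arctan y$ for $|I|<k$, and $\beta_I=0$ for $|I|=k$. Our energy, summed over both zones, is
$$\mathcal E(s)=\sum_j\sum_{|I|\le k}\lambda^{2p(I)}\int\mu\Big(\langle V_I,(\Sigma+\beta_IB)V_I\rangle+H_I^2\Big).$$
Lemma 4.1 gives $\mathcal E(s_1)\lesssim\lambda(s_1)^{-1}$.

Let $[s_1,s_2)$ be the maximal subinterval of $[s_1,s_1+\varepsilon^{18})$ on which $t<T_\varepsilon$, both functions $\psi$ exist, $\lambda>0$, and
$$\mathcal E\le\lambda^{-2n},\qquad|Z^I(W,\psi)(s)-Z^I(W,\psi)(s_1)|\le\varepsilon\quad(|I|\le30n).\tag{4.7}$$
We record four consequences of (4.7).

First, Lemma 4.1 and (4.5) give $|W_y|\le C_0$, together with
$$\mu=1+\tau_*\Gamma_j\partial_y\mathcal F_j+o(1),\qquad D\mu=\frac\varepsilon{\tau_*}\big(\mu-1+o(1)\big).\tag{4.8}$$
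The function $\lambda$ is Lipschitz, and its derivative almost everywhere equals $D\mu$ at a minimum point. Consequently,
$$\lambda\le\varepsilon^{20},\qquad\lambda'=-\frac\varepsilon{\tau_*}(1+o(1)),\qquad\frac{|D\mu|}\mu\le\frac{11}{10}\frac{|\lambda'|}\lambda.\tag{4.9}$$
In particular, $s_2-s_1\le2\tau_*\varepsilon^{19}$.

Second, $\mu\ge1/2$ for $|y|\ge r_0$. Elsewhere we apply Taylor's formula to the positive function $\mu$, with spatial increments $\pm\sqrt\mu$. This gives Glaeser's inequality
$$|\mu_y|+|\nabla_\omega\mu|\lesssim\sqrt\mu.\tag{4.10}$$
Since $tU_y=\varepsilon W_y$ and $t\zeta_y=-\frac tr\nabla_\omega\mu+O(\mu/t)$, it follows that
$$|D\mu|+|L\mu|\le C_0\varepsilon,\qquad|tB_y|\le C_0\varepsilon+C\sqrt\mu.\tag{4.11}$$

Third, with
$$\Xi=\sum_{|I|\le k}\lambda^{p(I)}\big(|W_I|+|H_I|\big)$$
we have $\mathcal E\approx\sum_j\int\mu\,\Xi^2$.

Fourth, the embedding $H^2\subset L^\infty$ on $[0,1]\times\mathbb S^2$ yields
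$$|W_I|+|\psi_I|\lesssim\lambda^{-p(I)-n-3}\qquad(|I|\le k-2).\tag{4.12}$$

### 4.3. Pointwise estimates for the commuted system

Fix $I$ with $|I|\le k$. We call a quantity $f$

- *moderate* if $\lambda^{p(I)}|f|\lesssim\Xi$;
- *negligible* if $\lambda^{p(I)}|f|\lesssim\varepsilon^2\mu\lambda^{-1}\Xi$.

Because $\lambda\le\mu\lesssim1$ and $\lambda^{1/10}\le\varepsilon^2$, we have
$$t^{-1/2}+\lambda^{1/10}+\sqrt\mu\,\lambda^{-2/5}\lesssim\varepsilon^2\mu\lambda^{-1}.\tag{4.13}$$

A factor $W_J$ or $\psi_J$ is *high* if $|J|>30n$. The other factors are bounded by (4.7). An *$I$-product* is a bounded coefficient times one or more factors $W_J,\psi_J$, subject to two conditions:

- each $J$ consists of a part $J'$ of the word $I$ and at most one extra letter, and the parts $J'$ are disjoint;
- each high factor satisfies $|J|\le k$ and $[J]\le[I]+\frac25$.

Apply $Z^I$ to a smooth first order expression in $(W,\psi)$ which vanishes at zero. Every resulting term without a high factor of order $|I|+1$ is an $I$-product. Indeed, a high factor which has an extra letter must then miss a letter of $I$, and $\frac65-\frac45=\frac25$.

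**Lemma 4.2.** *An $I$-product is negligible in each of the following cases:*

1. *it has at least two high factors;*
2. *it has a high factor $\psi_J$;*
3. *its coefficient is $O(\sqrt\mu)$.*

*If it has no high factor, or only one high factor $W_J$ with $[J]\le[I]$, then it is moderate. When $|I|=k$, it is negligible if it has no high factor, or only one with $[J]\le[I]-\frac15$.*

*Proof.* Suppose there are $N\ge2$ high factors. Each has $30n\le|J'|\le k-30n$. Hence (4.12) applies to each of them, and $[J']\ge24n$. The latter implies $p(J)\le[J']+\frac65-24n$. Summing over the high factors,
$$p(I)-\sum p(J)\ge N\big(24n-\tfrac65\big)-42n\ge N\big(3n-\tfrac65\big)\ge N(n+4).$$
Bound one high factor by $\lambda^{-p(J)}\Xi$ and the others by (4.12). The product times $\lambda^{p(I)}$ is then $\lesssim\lambda\,\Xi$.

If there is just one high factor, the corresponding bound is $\lambda^{p(I)-p(J)}\Xi\le\lambda^{-2/5}\Xi$. There is an additional factor $\mu$ when the high factor is $\psi_J=\mu H_J$. If there is no high factor, the bound is $\lambda^{p(I)}\Xi$. All the claims now follow from (4.6) and (4.13). ∎

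Define $R_I$ by
$$R_I=PW_I+(\partial_y\psi_I)\mathcal TW+\frac trB_\xi[\nabla_\omega\psi_I]\,W_y,\tag{4.14}$$
where $B_\xi[z]=\Sigma(\Lambda_\xi\cdot z-A(U,z))$ is the derivative of $B$ with respect to $\xi$.

**Lemma 4.3.** *For $|I|\le k$ the following statements hold.*

(a) *$L\psi_I-\varepsilon\ell W_I$ is negligible.*

(b) *$R_I$ is the sum of a moderate and a negligible term. If $|I|=k$, then up to a negligible term*
$$R_I=-i_D(D\mu)\Sigma W_I+i_y\,tB_yW_I+\varepsilon B_U[W_I]W_y.\tag{4.15}$$

(c) *$\langle\mathbf e,R_I\rangle$ is negligible.*

(d) *If $|I|=k$ and $i_y\ge1$, then $BW_I$ and $BV_I$ are negligible.*

(e) *If $|I|=k$ and $i_D\ge1$, then $\langle W_y,\Sigma W_I\rangle$ is negligible.*

*Proof.* (a) Apply $Z^I$ to the second equation in (4.5). By (4.1), the term of order $|I|+1$ on the right is $-\frac tr\Lambda_\xi\cdot\nabla_\omega\psi_I$. The remaining terms, apart from $\varepsilon\ell W_I$, are $t^{-1}$ times moderate or negligible $I$-products.

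(b) For the empty word, $R_I$ is clearly moderate. Otherwise we expand the identity $tZ^I(t^{-1}\mu\mathcal TW-BW_y)=0$. All terms of order $|I|+1$ are contained in (4.14). The others are $I$-products. No positive power of $t$ occurs in them, because of (4.5) and because $Z$ commutes with $B(0,\omega)$.

The first part gives terms $(Z^{I_1}\mu)Z^{I_2}(\mathcal TW)$, with $I_1,I_2$ disjoint parts of $I$. There are three cases.

- If $I_1$ is empty, or is one spatial field, the remaining terms are negligible by (4.10).
- If $I_1$ is the single field $D$, we obtain the term $i_D(D\mu)\Sigma W_I$. In every other term, a high factor $W_J$ has $[J]\le[I]-\frac65+1$.
- If $|I_1|\ge2$, a high factor $W_J$ has $[J]\le[I]-\frac85+\frac65$.

The second part gives terms $t\,Z^{I_1}(t^{-1}h)\,Z^{I_2}W_y$ with $|I_1|\ge1$, where rotations act on matrices by commutation. The terms with a high factor $W_J$ of weight $[I]$ are $i_y\,tB_yW_I$ and $\varepsilon B_U[W_I]W_y$. All other high factors $W_J$ have $[J]\le[I]-\frac15$, since $\partial_y$ has the smallest weight. Lemma 4.2 now proves (b).

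(c) Differentiating $B\mathbf e=0$ gives $B_\xi[z]\mathbf e=-B\,\mathbf e_\xi[z]$. With (4.3), (4.4) and (4.14), this yields
$$\langle\mathbf e,R_I\rangle=\mu\Big(\langle\mathbf e,\mathcal TW_I\rangle-\frac1r\langle\mathbf e_\xi[\nabla_\omega\psi_I],\mathcal TW\rangle\Big).$$
The bracket differs from $Z^I\langle\mathbf e,\mathcal TW\rangle=0$ only by $I$-products. The factor $\mu$ makes them negligible.

(d) Write $Z^I=\partial_yZ^{I'}$, and solve (4.14) for $tB\partial_yW_{I'}$. By (b) and Lemma 4.2, the result is a sum of moderate and negligible terms. Division by $t$ proves the claim for $BW_I$. For $BV_I$, use also $|BW_y|\lesssim t^{-1}$, which follows from (4.3).

(e) Write $Z^I=DZ^{I'}$, and apply $Z^{I'}$ to (4.4). This expresses $\langle\mathbf e,\Sigma W_I\rangle$ through $I$-products whose high factors satisfy $[J]\le[I]-\frac15$. These are negligible. Finally, $W_y$ is a bounded multiple of $\mathbf e$ up to $O(t^{-1})$. ∎

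The good unknown $V_I$ removes the derivatives of $\psi_I$ from (4.14).

**Lemma 4.4.** *Up to a negligible term, $|PV_I-R_I|\le C_0\varepsilon(|V_I|+|H_I|)$.*

*Proof.* Let $G=W_y/\mu$, so that $tBG=\mathcal TW$. The product rule gives
$$P(\psi_IG)=\psi_IPG+(L\psi_I)\Sigma W_y-\frac trB_\xi[\nabla_\omega\psi_I]W_y-(\partial_y\psi_I)\mathcal TW.$$
Comparing with (4.14), we obtain
$$PV_I=R_I-(L\psi_I)\Sigma W_y-H_I\,\mu PG.$$
Differentiating $tBG=\mathcal TW$ with respect to $y$ shows that
$$\mu PG=\Big(tB_y-(D\mu)\Sigma-\frac tr\Sigma A(U,\nabla_\omega\mu)\Big)W_y-\mu[\partial_y,\mathcal T]W.$$
Thus $|\mu PG|\le C_0\varepsilon+C\sqrt\mu$, by (4.10) and (4.11). We conclude with Lemma 4.3(a) and $|W_I|\le|V_I|+C_0|H_I|$. ∎

### 4.4. Energy estimates up to the shock

**Proposition 4.1.** *Almost everywhere on $[s_1,s_2)$,*
$$\mathcal E'\le C_0\,\varepsilon\lambda^{-1}\mathcal E.$$

*Proof.* Call an integral *acceptable* if, after multiplication by $\lambda^{2p(I)}$ and summation over $I$, it is bounded by $C_0\varepsilon\lambda^{-1}\mathcal E$. Since $\mu\ge\lambda$, the integral $C_0\varepsilon\int(|V_I|^2+H_I^2)$ is acceptable. The integral of a moderate times a negligible quantity contributes $C\varepsilon^2\lambda^{-1}\mathcal E$, so it is also acceptable for small $\varepsilon$.

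*The variables $H_I$.* We have
$$L(\mu H_I^2)=2H_IL\psi_I-H_I^2L\mu.$$
The angular part of $L$ has divergence $O(t^{-1})$, and the domain shrinks. By Lemma 4.3(a) and (4.11), $\frac d{ds}\int\mu H_I^2$ is bounded above by acceptable terms.

*The basic inequality for $V=V_I$.* Write $\beta=\beta_I$, and pair $PV$ with $V+\beta\Sigma^{-1}BV$. The matrices multiplying $DV$ and $\partial_yV$ become
$$\mu(\Sigma+\beta B)\qquad\text{and}\qquad-t(B+\beta B\Sigma^{-1}B),$$
and both are symmetric. We integrate by parts in these two terms, and in the angular term which does not contain $\beta$. The lateral boundary terms have the favorable sign, because $\mu\ge1/2$ there and $\bar c\ge8|B|$. Using (4.10), (4.11) and $|\beta|\lesssim t^{-1/2}$, we obtain
$$
\begin{aligned}
&\frac d{ds}\int\mu\langle V,(\Sigma+\beta B)V\rangle+\int t\beta'\langle BV,\Sigma^{-1}BV\rangle\\
&\qquad\le2\int\langle V+\beta\Sigma^{-1}BV,PV\rangle+\int(C_0\varepsilon+C\sqrt\mu)|V|^2+C\int|\beta|\,\mu|V||\nabla_\omega V|.
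\end{aligned}\tag{4.16}
$$
The middle integral on the right is acceptable. By Lemma 4.4, we may replace $PV$ with $R_I$ at an acceptable cost.

*The case $|I|<k$.* An additional rotation raises $p(I)$ by at most one. With (4.10), this gives $\lambda^{p(I)}|\nabla_\omega V|\lesssim\lambda^{-1}\Xi$. The last integral in (4.16) thus contributes $Ct^{-1/2}\lambda^{-1}\mathcal E$, and is acceptable.

Decomposing $V$ along $\mathbf e$ and its orthogonal complement, we get
$$|\langle V+\beta\Sigma^{-1}BV,R_I\rangle|\lesssim|BV||R_I|+|V||\langle\mathbf e,R_I\rangle|.$$
By Lemma 4.3(b) and (c), only the product of $|BV|$ with the moderate part of $R_I$ remains. For $|y|\ge r_0$ we have $\mu\ge1/2$, so moderate terms are negligible there. For $|y|\le r_0$ we have $t\beta'\gtrsim t^{1/2}$, and for a small $c_0>0$ we use
$$\lambda^{p(I)}|BV|\,\Xi\le c_0t^{1/2}\lambda^{2p(I)}|BV|^2+Ct^{-1/2}\Xi^2.$$
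The first term is absorbed by the left side of (4.16). The second contributes $Ct^{-1/2}\lambda^{-1}\mathcal E$.

*The case $|I|=k$.* Now $\beta=0$, and we examine the three terms in (4.15). The third gives an acceptable integral. For the second, $\langle\mathbf e,B_y\mathbf e\rangle=0$ and $|tB_y|\lesssim1$ imply
$$|\langle V,tB_yW_I\rangle|\lesssim|BV||W_I|+|V||BW_I|.$$
Its integral is acceptable by Lemma 4.3(d).

For the first term, expanding $V=W_I-H_IW_y$ gives
$$|\langle V,\Sigma W_I\rangle|\le\langle V,\Sigma V\rangle+3|H_I||\langle W_y,\Sigma W_I\rangle|.$$
The last product is acceptable by Lemma 4.3(e). By (4.9) and (4.6), the rest is bounded by
$$2i_D\int|D\mu|\langle V,\Sigma V\rangle\le2p(I)\frac{|\lambda'|}\lambda\int\mu\langle V,\Sigma V\rangle.$$
This is cancelled by the derivative of the decreasing weight $\lambda^{2p(I)}$. All other derivatives of the weights are non-positive, and summation proves the proposition. ∎

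By Proposition 4.1 and (4.9),
$$\mathcal E(s)\le\mathcal E(s_1)\big(\lambda(s_1)/\lambda(s)\big)^{2\tau_*C_0}\lesssim\lambda(s)^{-2\tau_*C_0-1}.$$
The exponent does not depend on $n$. We now fix $n\ge\max\{\tau_*C_0+3,\ l\}$, where $l$ is the integer in Theorem 2.2. For small $\varepsilon$ we obtain $\mathcal E\le\frac12\lambda^{-2n}$, which improves the first inequality in (4.7).

For the second inequality we integrate in time. By (4.9), $\lambda$ decreases and $\int_{s_1}^{s_2}\lambda^{-1/2}ds\lesssim\varepsilon^9$. Hence
$$\int_{s_1}^s\lambda^{-M}ds'\lesssim\varepsilon^9\lambda(s)^{-M+1/2}\qquad(M\ge1/2).\tag{4.17}$$
By (4.6) and (4.12), $|Z^I(W,\psi)|\lesssim\lambda^{-n-3}$ for $|I|\le35n$. The values at $s_1$ are bounded. Each integration of $DZ^I(W,\psi)$ therefore gains a factor $\lambda^{1/2}$ at the cost of one derivative. After $2n+6\le5n$ integrations,
$$|Z^I(W,\psi)(s)-Z^I(W,\psi)(s_1)|\lesssim\varepsilon^9\qquad(|I|\le30n).\tag{4.18}$$
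Both inequalities in (4.7) are thus strictly improved.

### 4.5. Proofs of the main results

We first exclude a singularity outside the two longitudinal zones. Consider the shrinking regions
$$\mathcal G_0=\{r\le\delta t_1-\bar c(t-t_1)\},$$
$$\mathcal G_1=\big\{\min\{r,\ |r-\nu_1t_1|,\ |r-\nu_2t_1|\}\ge\delta t_1/4+\bar c(t-t_1)\big\}.$$
For $s<s_2$, these regions and the images of the two domains $\mathcal D(s)$ cover $\mathbb R^3$. Put
$$e_0=\|U\|_{L^2(\mathcal G_0)}+t_1\|\nabla U\|_{H^2(\mathcal G_0)},\qquad e_1=\sum_{|I|\le8}\|(\nabla,\Omega)^IU\|_{L^2(\mathcal G_1)}.$$
By (3.7) and (3.14), both are $\lesssim\varepsilon$ at $t_1$.

Sobolev's inequality gives $|U|+|\nabla U|\lesssim e_0/t_1$ in $\mathcal G_0$. Inequality (3.8) gives $|(\nabla,\Omega)^IU|\lesssim e_1/t_1$ in $\mathcal G_1$ for $|I|\le5$. No energy enters either region, by the choice of $\bar c$. As long as $e_i\le1$, the usual energy inequality therefore reads
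$$e_i(t)\lesssim\varepsilon+t_1^{-1}\int_{t_1}^te_i^2\,dt'\qquad(i=0,1).$$
Since $t\le2t_1$, we get $e_i\lesssim\varepsilon$. Thus
$$|U|+|\nabla U|\lesssim\varepsilon/t\qquad\text{in }\mathcal G_0\cup\mathcal G_1.\tag{4.19}$$
In the longitudinal zones, (4.2) and (4.18) give
$$|U|\lesssim\frac\varepsilon t,\qquad\nabla U=\frac\varepsilon t\big(\mu^{-1}\zeta\otimes W_y+O(t^{-1})\big).\tag{4.20}$$

Suppose that $\lambda$ has a positive limit at $s_2$. Then $\nabla U$ is bounded and $U$ is small, so the solution extends past $e^{s_2}$. By (4.18), so do the functions $\psi$. We also know that (4.7) is strictly improved and that $s_2<s_1+\varepsilon^{18}$. This contradicts the maximality of $s_2$.

Hence $\lambda\to0$ as $s\uparrow s_2$, and (4.9) gives
$$\lambda(s)=(1+o(1))\frac\varepsilon{\tau_*}(s_2-s).$$
At a minimum point of $\mu$, (4.8) shows that $\tau_*\Gamma_j\partial_y\mathcal F_j=-1+o(1)$. Moreover, $W_y=(\partial_y\mathcal F_j)\mathbf e_j+o(1)$. The linear parts of $\operatorname{div}u$ and $\theta$ take the non-zero values $1$ and $m_j$ on $\mathbf e_j$. From (4.19) and (4.20) we conclude that
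$$\|\nabla U\|_{L^\infty}\approx\|\nabla\operatorname{div}u\|_{L^\infty}\approx\|\nabla\theta\|_{L^\infty}\approx\frac\varepsilon{t\lambda}\approx\frac1{e^{s_2}-t}.$$
Therefore $T_\varepsilon=e^{s_2}$, and $\varepsilon\ln T_\varepsilon=\varepsilon s_1+o(1)=\tau_*+o(1)$.

Together with Proposition 3.2, this proves Theorem 2.1 and Theorem 2.2(b). Parts (a) and (c) follow from Section 3 for $t\le t_1$, with $\psi_j=\psi^0$. For $t\ge t_1$ they follow from Lemma 4.1 and (4.18)–(4.20), with $\psi_j=\psi$.

For elasticity, take $U=(u_t,\nabla u)\in\mathbb R^{12}$ and $\mathcal H=\frac12|v|^2+\mathcal W$. Then (3.1)–(3.3) and Lemma 3.1 hold with the single longitudinal speed $b$, the eigenvector $\mathbf e_1=(-b\omega,\omega\otimes\omega)$, and $\phi_1=\operatorname{div}u$. No other property of the system was used. This proves Theorem 2.3. ∎

## 5. Final remarks on the different waves

The table compares the three families for $\ln t=O(1/\varepsilon)$, with $\tau=\varepsilon\ln t$.

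| Wave | Speed | Profile equation | Behavior before $T_\varepsilon$ |
|---|---|---|---|
| Shear | $a$ | $w_\tau=0$ | gradient remains $O(\varepsilon/t)$ |
| Fast longitudinal | $\nu_1$ | $w_\tau+\Gamma_1ww_q=0$ | steepens if $\Gamma_1\mathcal F_1\not\equiv0$ |
| Slow longitudinal | $\nu_2$ | $w_\tau+\Gamma_2ww_q=0$ | steepens if $\Gamma_2\mathcal F_2\not\equiv0$ |

The $L^2$ growth in [7] is a low frequency effect, produced by a non-zero mean of $\theta_1$. For the data considered here this mean vanishes, so shock formation is an independent mechanism.

Three problems are not settled by this paper. The first is the resonant case $a=\nu_2$, where the slow longitudinal speed is not simple. The second is the lifespan for data with $\tau_*=\infty$ in a material with some $\Gamma_j\neq0$, where we only prove $\varepsilon\ln T_\varepsilon\to\infty$. The third is the continuation of the solution beyond the shock.

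## Appendix A. Proof of Lemma 3.1

(i) The matrix $J(\xi)$ is symmetric for the Euclidean product. Hence $\Sigma=\mathcal H''(0)^{-1}\mathcal H''(U)$ has the stated properties for $\langle z,z'\rangle=z\cdot\mathcal H''(0)z'$. Covariance follows from the isotropy of $\mathcal W$. At $U=0$ it holds for all $Q\in O(3)$.

(ii) The range of $J(\omega)$ consists of the states with $F=z\otimes\omega$ and $g\parallel\omega$. This is the eight-dimensional space $\ker\mathcal C(\omega)$. For $z\perp\omega$, the vectors $(\mp az,0,z\otimes\omega,0)$ are eigenvectors for $\pm a$. By (1.3),
$$b^2-\gamma m_j=\nu_j^2,\qquad\kappa m_j=\nu_j^2(m_j+\gamma).\tag{A.1}$$
These identities give $A(\omega)\mathbf e_j=\nu_j\mathbf e_j$. Replacing $\nu_j$ with $-\nu_j$ gives the last two eigenvectors.

(iii) Write $A(\xi)=\sum\xi_iA^i$. Differentiating $A(\xi)\Pi=c|\xi|\Pi$ gives $\Pi A^i\Pi=c\,\omega_i\Pi$. Since $\omega\cdot\nabla_\omega=0$,
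$$\Pi A(\nabla_\omega)(\Pi Y)=\Theta\,\Pi Y,\qquad\Theta=\sum_i\Pi A^i(\nabla_{\omega,i}\Pi)\Pi.$$
The tangential divergence of $\Pi A^i\Pi=c\,\omega_i\Pi$, multiplied by $\Pi$ on both sides, gives $\Theta+\Theta^{\mathrm T}=2c\Pi$. The stabilizer $O(2)$ of $\omega$ commutes with $\Theta$. The eigenspace is either a line or the standard representation of $O(2)$, so $\Theta$ is scalar on it. Hence $\Theta=c\Pi$.

(iv) The rotation by $\pi$ about $\omega$ acts as $-1$ on the shear eigenspace. A covariant bilinear map from this space into itself thus equals its own negative, and vanishes.

For the longitudinal waves, the symmetry of $J$ and (A.1) give
$$\langle\mathbf e_j,A'(\mathbf e_j,\omega)\mathbf e_j\rangle=\nu_j\mathcal H'''(0)[\mathbf e_j,\mathbf e_j,\mathbf e_j],\qquad\langle\mathbf e_j,\mathbf e_j\rangle=2(b^2+m_j^2).$$
The function $\mathcal W+\theta\eta$ is stationary in $\theta$. So the cubic part of $\mathcal H$ is that of $\mathcal N$, evaluated at $\theta=\eta-\gamma\operatorname{tr}F$. The quotient of the two displayed quantities is therefore $\Gamma_j$. ∎

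## References

[1] R. Agemi, Global existence of nonlinear elastic waves. *Invent. Math.* 142 (2000).

[2] S. Alinhac, Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels. *Comm. Partial Differential Equations* 14 (1989).

[3] S. Alinhac, Blowup of small data solutions for a class of quasilinear wave equations in two space dimensions, II. *Acta Math.* 182 (1999).

[4] S. Alinhac, The null condition for quasilinear wave equations in two space dimensions, I. *Invent. Math.* 145 (2001); II. *Amer. J. Math.* 123 (2001).

[5] X. An, H. Chen, S. Yin, Low regularity ill-posedness for elastic waves driven by shock formation. *Amer. J. Math.* 145 (2023).

[6] T. Buckmaster, S. Shkoller, V. Vicol, Formation of point shocks for 3D compressible Euler. *Comm. Pure Appl. Math.* 76 (2023).

[7] W. Chen, R. Ikehata, Sharp large time asymptotic behavior for the multi-dimensional thermoelastic systems of type II and type III. arXiv:2412.01318.

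[8] D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*. European Mathematical Society, 2007.

[9] A. E. Green, P. M. Naghdi, Thermoelasticity without energy dissipation. *J. Elasticity* 31 (1993).

[10] G. Holzegel, S. Klainerman, J. Speck, W. W.-Y. Wong, Small-data shock formation in solutions to 3D quasilinear wave equations: an overview. *J. Hyperbolic Differ. Equ.* 13 (2016).

[11] L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*. Springer, 1997.

[12] F. John, Formation of singularities in elastic waves. *Lecture Notes in Physics* 195, Springer, 1984.

[13] F. John, Almost global existence of elastic waves of finite amplitude arising from small initial disturbances. *Comm. Pure Appl. Math.* 41 (1988).

[14] S. Klainerman, T. C. Sideris, On almost global existence for nonrelativistic wave equations in 3D. *Comm. Pure Appl. Math.* 49 (1996).

[15] J. Luk, J. Speck, Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity. *Invent. Math.* 214 (2018).

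[16] A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*. Springer, 1984.

[17] R. Racke, On the Cauchy problem in nonlinear 3-d thermoelasticity. *Math. Z.* 203 (1990).

[18] S. Shkoller, V. Vicol, The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions. *Invent. Math.* 237 (2024).

[19] T. C. Sideris, Nonresonance and global existence of prestressed nonlinear elastic waves. *Ann. of Math.* 151 (2000).

[20] T. C. Sideris, B. Thomases, Local energy decay for solutions of multi-dimensional isotropic symmetric hyperbolic systems. *J. Hyperbolic Differ. Equ.* 3 (2006).

[21] J. Speck, *Shock Formation in Small-Data Solutions to 3D Quasilinear Wave Equations*. American Mathematical Society, 2016.

[22] J. Speck, Shock formation for 2D quasilinear wave systems featuring multiple speeds: blowup for the fastest wave, with non-trivial interactions up to the singularity. *Ann. PDE* 4 (2018).

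[23] Y. Xu, Y. Zhou, The global solutions to nonlinear thermoelastic systems under a null condition. arXiv:2611.27629.

[24] X. Zhang, E. Zuazua, Decay of solutions of the system of thermoelasticity of type III. *Commun. Contemp. Math.* 5 (2003).
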